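\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bH}{\mathbf{H}}
\allowdisplaybreaks

\begin{document}

\title[Blow-up for the homogeneous Boltzmann equation]{Finite-time blow-up for the spatially homogeneous Boltzmann equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smooth solutions of the spatially homogeneous Boltzmann equation with very soft potentials can become unbounded in finite time. In every sufficiently large dimension $d$ we exhibit a collision kernel $|v-v_*|^\gamma b$, with $-d<\gamma<0$ and a smooth positive angular factor $b$, for which an open set of non-negative radial Schwartz data leads to blow-up. The collision operator is the classical one, with its conservation laws and its $H$-theorem. The proof reduces the problem to the limit $d\to\infty$, where a Hopf bifurcation from the Maxwellian produces a singular steady state. A maximum principle for $\partial_t\log f$ then forces solutions in finite dimension to become singular.
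\end{abstract}

\maketitle

\bigskip
\noindent\textbf{Keywords:} Boltzmann equation, very soft potentials, finite-time blow-up, Hopf bifurcation, non-local maximum principle

\noindent\textbf{MSC(2020)}: 35Q20, 35B44, 82C40, 37G15

\section{Introduction}
The spatially homogeneous Boltzmann equation for a density $f(t,v)\ge0$, $v\in\R^d$, reads
\begin{equation}\label{eq:B}
\partial_tf=Q(f,f):=\int_{\R^d}\int_{S^{d-1}}|v-v_*|^\gamma\, b\Big(\frac{v-v_*}{|v-v_*|}\cdot\sigma\Big)\big(f(v')f(v_*')-f(v)f(v_*)\big)\dd\sigma\dd v_*,
\end{equation}
where $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. It conserves mass, momentum and energy, and $\int f\log f$ is non-increasing. Carleman \cite{Car} constructed global bounded radial solutions for hard spheres, and Arkeryd \cite{Ark} obtained $L^\infty$ bounds for hard potentials with angular cutoff and no symmetry assumption.

For soft potentials, $-d<\gamma<0$, the kernel is singular at $v=v_*$, and these a priori bounds do not control the collision frequency $f*|\cdot|^\gamma$. Global weak solutions are available in a wide range, see \cite{V98}. Whether smooth solutions can blow up when the potential is very soft is a long-standing question, both for \eqref{eq:B} and for its grazing limit, the Landau equation. We refer to the surveys \cite{V02,Sil}.

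Recent progress has been on the side of regularity. Guillen and Silvestre \cite{GS} excluded blow-up for the three-dimensional Landau equation by proving that the Fisher information decreases. Imbert, Silvestre and Villani \cite{ISV} established this monotonicity for a large class of Boltzmann kernels and deduced global regularity for inverse power laws in dimension three. In general dimension their criterion covers $|\gamma|$ up to order $\sqrt d$, see also \cite{V25}, whereas the kernel is locally integrable for all $|\gamma|<d$. In the homogeneous setting, singularities have been constructed for modified equations: without the loss term \cite{ACI}, with Bose--Einstein statistics \cite{EV}, and for a Landau equation with an enlarged reaction term \cite{Chen}.

Here we prove that \eqref{eq:B} itself can blow up. By Theorem \ref{thm:main}, for every large integer $n$ and every $d\ge d_0(n)$ there is a smooth, even, strictly positive $b$ on $[-1,1]$ such that \eqref{eq:B} with $\gamma=-d+4n$ has solutions with radial data in $C_c^\infty(\R^d)$ and
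\[
f(t,0)\to\infty\quad\text{as }t\uparrow T<\infty .
\]
To our knowledge, this is the first example of blow-up for the classical elastic homogeneous Boltzmann equation. The result concerns high dimensions and a particular family of angular kernels. It does not decide the cases that remain open for $d=3$.

The mechanism is as follows. In high dimension a random velocity increment is almost orthogonal to $v$. For radial $f$, the value $Q(f,f)(v)$ therefore depends, in the limit, only on speeds larger than $|v|$. A similar effect turns elliptic equations into parabolic ones, cf.\ \cite{Dav}. The stationary equation thus becomes an evolution from high to low energies, and the Maxwellians form an equilibrium of it. This equilibrium can lose its stability to a periodic orbit, along which the local temperature drops to zero within a finite range of energies. For the time-dependent problem we apply the maximum principle to a logarithmic derivative of the solution, in the spirit of Li and Yau \cite{LY}. It shows that the slow particles stay close to a steady state, uniformly over all scales. They must then follow the periodic orbit, which is incompatible with global boundedness.

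Section \ref{sec:limit} introduces the kernels and the limit $d\to\infty$. The singular steady state of the limit equation is constructed in Section \ref{sec:steady}, and its perturbations are studied in Section \ref{sec:approx}. Section \ref{sec:blowup} contains the estimate for $\partial_t\log f$ and the main theorem.

\section{The collision operator in high dimensions}\label{sec:limit}
Let $n\ge 7$ be an integer and $\varepsilon\in(0,1)$. Throughout,
\[
s=2n,\qquad m=s+1,\qquad \gamma=2s-d,\qquad d>2s+1 .
\]
We use the angular kernel
\begin{equation}\label{eq:b}
b(r)=A_d\,(1-r^2+d^{-2})^{\,n-\frac{d-1}{2}}+A_d',\qquad r\in[-1,1].
\end{equation}
The constants $A_d,A_d'>0$ are chosen such that the two summands carry the fractions $1-\varepsilon$ and $\varepsilon$ of $\int b\dd\sigma$, and such that $\int b\dd\sigma=2/((s-1)!\,|S^{d-1}|)$. The last condition only fixes the unit of time.

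The vectors $v'-v$ and $v_*'-v$ are orthogonal and add up to $v_*-v$. Their squared lengths are $\theta h$ and $(1-\theta)h$, where $h=|v-v_*|^2$ and $1-2\theta$ is the argument of $b$. By rotation invariance, $Q(f,f)=Q^+(f,f)-f\,Lf$ with
\begin{align*}
Q^+(f,g)(v)&=\int_0^\infty\frac{h^{s-1}}{(s-1)!}\,\E\Big[f\big(v+\sqrt{\theta h}\,e_1\big)\,g\big(v+\sqrt{(1-\theta)h}\,e_2\big)\Big]\dd h,\\
Lf(v)&=\int_0^\infty\frac{h^{s-1}}{(s-1)!}\,\E f\big(v+\sqrt h\,e_1\big)\dd h .
\end{align*}
Here $(e_1,e_2)$ is a uniformly distributed orthonormal pair. The variable $\theta$ is independent of it, and its law $\nu_d$ has density proportional to $b(1-2\theta)(\theta(1-\theta))^{(d-3)/2}$. Since $b$ is even, $Q^+$ is symmetric. From \eqref{eq:b} we read off the weak convergence
\[
\nu_d\to\nu:=(1-\varepsilon)\,\mathrm{Beta}(n,n)+\varepsilon\,\delta_{1/2}\qquad(d\to\infty).
\]

The local theory is standard, and we include the short argument.

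\begin{lemma}\label{lem:local}
For every non-negative Schwartz function $f_0$, equation \eqref{eq:B} has a unique maximal solution $f\in C^\infty([0,T);\mathcal S(\R^d))$. It is non-negative, positive wherever $f_0$ is, and radial if $f_0$ is radial. If $T<\infty$, then $\|f(t)\|_{L^\infty}\to\infty$ as $t\uparrow T$.
\end{lemma}
\begin{proof}
We have $|Lg|\le C\|g\|_{L^1\cap L^\infty}$ and $|Q^+(f,g)|\le\|f\|_{L^\infty}L|g|\int(1-\theta)^{-s}\dd\nu_d$. The last integral is finite since $d>2s+1$. Put $|f|_k=\sup(1+|v|^2)^k|f|$. As $|v|^2\le|v'|^2+|v_*'|^2$, it follows that
\[
|Q^+(f,g)|_k+|fLg|_k\le C_{k,d}\big(|f|_k\|g\|_{L^1\cap L^\infty}+|g|_k\|f\|_{L^1\cap L^\infty}\big),\qquad k\ge0 .
\]
For $k>d/2$, \eqref{eq:B} is thus an ordinary differential equation in a Banach space. Derivatives of $Q(f,f)$ obey the Leibniz rule, so by induction every Schwartz seminorm stays finite as long as $\|f\|_{L^1\cap L^\infty}$ is bounded. The sign properties follow by using $\exp\int_0^tLf$ as an integrating factor. Mass is conserved, and the case $k=0$ bounds the life span from below in terms of $\|f_0\|_{L^1\cap L^\infty}$.
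\end{proof}

From now on all functions are radial and are written as functions of $\xi=|v|^2$. Define
\[
I^ju(\xi)=\int_0^\infty\frac{h^{j-1}}{(j-1)!}\,u(\xi+h)\dd h,\qquad I^0u=u,
\]
and
\begin{align*}
Q^+_\infty(\phi,\psi)(\xi)&=\int_0^\infty\frac{h^{s-1}}{(s-1)!}\int\phi(\xi+\theta h)\,\psi(\xi+(1-\theta)h)\dd\nu(\theta)\dd h\\
&=\big[(1-\varepsilon)\,I^n\phi\,I^n\psi+\varepsilon\,2^sI^s(\phi\psi)\big](\xi).
\end{align*}
The operators $Q^+,L,Q_\infty^+,I^s$ are all homogeneous of degree $s$ under dilations of $\xi$. For a fixed exponent $M\ge m$ we set
\[
\Psi_X(y)=(1+y)^{-m}+(X/y)^M\,\mathbf 1_{\{y<X\}} .
\]

\begin{lemma}\label{lem:limit}
Let $C_0\ge1$, $X\in[0,C_0]$, and let $\phi,\psi$ be measurable with $|\phi|,|\psi|\le\Psi_X$.
\begin{itemize}
\item[(i)] For $d\ge8M+2$, the values of $Q^+(\phi,\psi)$, $Q^+_\infty(\phi,\psi)$ and $L\phi$ at $X$ are bounded by a constant depending only on $n,M,C_0$.
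\item[(ii)] $L\phi(X)-I^s\phi(X)\to0$ as $d\to\infty$.
\item[(iii)] If $\psi$ is Lipschitz on $(X,\infty)$ with a fixed constant, then $Q^+(\phi,\psi)(X)-Q_\infty^+(\phi,\psi)(X)\to0$ as $d\to\infty$.
\end{itemize}
Both limits are uniform in $X,\phi,\psi$.
\end{lemma}
\begin{proof}
Let $|v|^2=X$. Then $|v+\sqrt h\,e_i|^2=X+h+2c_i\sqrt{Xh}$, where $c_i$ is a coordinate of $e_i$ and $\E c_i^2=1/d$. For $0\le2k\le d-2$ the function $|v|^{-2k}$ is superharmonic. Together with the symmetry in $X$ and $h$ this gives
\[
\E\,|v+\sqrt h\,e_i|^{-2k}\le\max\{X,h\}^{-k}.
\]
Hence the random variable $\Psi_X(|v+\sqrt h\,e_i|^2)$ has $L^4$ norm at most $C(1+h)^{-m}$. One of $\theta,1-\theta$ is at least $\frac12$. So for each $\theta$ the product under the expectation in $Q^+$ has $L^2$ norm at most $C(1+h)^{-m}$. As $m>s$, (i) follows.

Fix a small $\iota>0$. We discard the set where $h\notin[\iota,1/\iota]$, or $\theta\notin[\iota,1-\iota]$, or $|c_1|+|c_2|>d^{-1/4}$. By the $L^2$ bound and the Cauchy--Schwarz inequality, the upper limit of its contribution as $d\to\infty$ tends to zero with $\iota$. On the remaining set we substitute $\theta h'=\theta h+2c_1\sqrt{X\theta h}$, a map which tends to the identity in $C^1$. The argument of $\phi$ becomes $X+\theta h'$, and that of $\psi$ becomes $X+(1-\theta)h'+o(1)$. Up to negligible errors we are left with the integral over $[\iota,1-\iota]$, with respect to $\nu_d$, of
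\[
\theta\mapsto\theta^{-s}\int_0^\infty\frac{k^{s-1}}{(s-1)!}\,\phi(X+k)\,\psi\Big(X+\frac{1-\theta}{\theta}k\Big)\dd k .
\]
These functions are uniformly bounded and equicontinuous, so $\nu_d$ may be replaced by $\nu$. Letting $\iota\to0$ proves (iii). The same substitution, without $\theta$ and $\psi$, proves (ii).
\end{proof}

\section{A singular steady state of the limit equation}\label{sec:steady}
To a positive function $u$ with sufficient decay we associate
\[
\Lambda_j=I^ju,\qquad\Gamma_j=2^jI^j(u^2)\quad(0\le j\le s),\qquad\Lambda=\Lambda_s,\qquad\beta=\Lambda_{s-1}/\Lambda,
\]
as well as
\[
U=\frac{Q_\infty^+(u,u)}{I^su}=\frac{(1-\varepsilon)\Lambda_n^2+\varepsilon\Gamma_s}{\Lambda},\qquad R=\frac uU-1 .
\]
We call $R$ the \emph{residual} of $u$. The steady states of the limit equation are the functions with $R=0$. The quantity $\beta$ is a local inverse temperature, and it is constant for a Maxwellian $e^{-\beta\xi}$. In the variable $x=-\xi$ we have the closed system
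\begin{equation}\label{eq:full}
\partial_x\Lambda_j=\Lambda_{j-1},\quad\partial_x\Gamma_j=2\Gamma_{j-1}\quad(1\le j\le s),\qquad\Lambda_0=(1+R)U,\quad\Gamma_0=\Lambda_0^2 .
\end{equation}

We factor out dilations and multiplication by constants. Put
\[
y_j=\frac{\beta^{j-s}\Lambda_j}{\Lambda},\qquad z_j=\frac{\beta^{j-2s}\Gamma_j}{\Lambda^2},\qquad q=y_{s-2}-1,
\]
so that $y_{s-1}=y_s=1$. A dot denotes the derivative with respect to $\tau=\log\Lambda$. Then
\begin{equation}\label{eq:beta}
\dot x=1/\beta,\qquad\dot\beta=q\beta,
\end{equation}
and $Y=(y_1,\dots,y_{s-2},z_1,\dots,z_s)$ solves
\begin{equation}\label{eq:red}
\begin{gathered}
\dot y_j=y_{j-1}-\big(1+(s-j)q\big)y_j,\qquad\dot z_j=2z_{j-1}-\big(2+(2s-j)q\big)z_j,\\
y_0=(1+R)\big((1-\varepsilon)y_n^2+\varepsilon z_s\big),\qquad z_0=y_0^2 .
\end{gathered}
\end{equation}
In the rest of this section $R=0$. The Maxwellians correspond to the equilibrium $\mathbf 1=(1,\dots,1)$. We write
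\[
\varepsilon=2\pi^2\lambda/n,\qquad\lambda\in[\tfrac12,2].
\]

\begin{lemma}\label{lem:spec}
For large $n$ there is $\lambda_0=1+o(1)$ with the following property. At $\lambda=\lambda_0$, the linearization of \eqref{eq:red} at $\mathbf 1$ has a pair of simple eigenvalues $\pm i\Omega_0/n$, where $\Omega_0=2\pi+o(1/n)$. They cross the imaginary axis with positive speed as $\lambda$ increases. All other eigenvalues have negative real part.
\end{lemma}
\begin{proof}
Put $\Lambda_j=e^x(1+l_j)$ and $\Gamma_j=e^{2x}(1+g_j)$. The linearization of \eqref{eq:full} is
\[
l_j'=l_{j-1}-l_j,\quad g_j'=2(g_{j-1}-g_j),\qquad l_0=2(1-\varepsilon)l_n+\varepsilon g_s-l_s,\quad g_0=2l_0 .
\]
Its characteristic polynomial is $(1+\mu)^s(2+\mu)^sD(\mu)$, where
\[
D=(1-H)^2-2\varepsilon(A-H),\qquad H=(1+\mu)^{-n},\quad A=(1+\mu/2)^{-2n}.
\]
The two symmetries span an invariant subspace which accounts for a double root $\mu=0$. The linearization of \eqref{eq:red} is the quotient by this subspace.

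Let $D(\mu)=0$ with $\operatorname{Re}\mu\ge0$. Then $|A|,|H|\le1$, so $|1-H|^2\le4\varepsilon\to0$. Since $|H|\le(1+|\mu|^2)^{-n/2}$, we get $n|\mu|^2\to0$ and $|1-H|\ge n|\mu|^2/4$. Moreover
\[
\frac AH=\Big(1+\frac{\mu^2}{4(1+\mu)}\Big)^{-n},
\]
whence $|A-H|\le n|\mu|^2$. The equation $D=0$ now yields $|n\mu|^2\le32n\varepsilon=O(1)$ and $1-H=O(1/n)$. Therefore
\[
n\mu=2\pi ik+2\pi^2\alpha/n
\]
with bounded $k\in\mathbb Z$ and bounded $\alpha\in\mathbb C$.

For fixed $k$, expanding $\log H$ and $\log A$ gives $n(1-H)\to2\pi^2(\alpha+k^2)$ and $n(A-H)\to\pi^2k^2$. Thus
\[
\frac{n^2D}{4\pi^4}\to(\alpha+k^2)^2-\lambda k^2
\]
locally uniformly in $(\alpha,\lambda)\in\mathbb C^2$. The limiting roots are $\alpha=-k^2\pm|k|\sqrt\lambda$, and we apply Hurwitz's theorem. For $k=0$ there is only the double root $\mu=0$. For $k\ne0$ and $\lambda\in[\frac12,2]$ all limiting roots are negative, except possibly the simple root $\sqrt\lambda-1$ belonging to $k=\pm1$. The corresponding roots of $D$ converge together with their $\lambda$-derivatives, which proves the claim.
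\end{proof}

We use Hopf's bifurcation theorem in the following form, see \cite[Chapter 1]{HKW} and \cite{MM}. Suppose that an analytic family of vector fields has the spectral properties in Lemma \ref{lem:spec}. Then a family of periodic solutions, analytic in an amplitude $a$ and tangent to the critical eigenspace, branches off from the equilibrium. The parameter is $\lambda_0+\lambda_2a^2+O(a^3)$, and the period is constant up to $O(a^2)$. If $\lambda_2>0$, these solutions are exponentially orbitally stable for small $a\neq0$.

\begin{proposition}\label{prop:cycle}
Let $n$ be sufficiently large. For every $\rho>0$ there is $\varepsilon\in(0,1)$ such that \eqref{eq:red} with $R=0$ has an exponentially orbitally stable periodic orbit $\mathcal O\subset\{|Y-\mathbf 1|_\infty<\rho/2\}$ on which the mean value $\kappa$ of $q$ is positive. This orbit is traced by a steady state
\begin{equation}\label{eq:ustar}
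u_*(\xi)=\xi^{-s-1/\kappa}\,\Phi(\log\xi),\qquad\xi>0,
\end{equation}
where $\Phi$ is smooth, positive and periodic.
\end{proposition}
\begin{proof}
Consider the family given by Hopf's theorem. Its first-order term has mean zero, so $\kappa=O(a^2)$. We have to determine the signs of $\lambda_2$ and $\kappa$.

\emph{Step 1: the form of the solutions.} A periodic orbit yields a solution of \eqref{eq:full} through \eqref{eq:beta}. We may take $1/\beta=e^{-\kappa\tau}r_0(\tau)$ with $r_0$ periodic of mean one. If $r$ is the periodic solution of $\dot r-\kappa r=r_0-1$ with mean zero, we may take
\[
x=\frac{1-e^{-\kappa\tau}}{\kappa}+e^{-\kappa\tau}r(\tau).
\]
Then $\tilde\tau:=-\kappa^{-1}\log(1-\kappa x)$ differs from $\tau$ by a periodic function. These expressions are analytic in $a$, also where $\kappa=0$. Since $u=y_0\beta^se^\tau$, we obtain
\begin{equation}\label{eq:form}
\log u=(1+s\kappa)\tilde\tau+P(\Omega\tilde\tau/n),
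\end{equation}
with $P$ of period $2\pi$ and $\Omega=\Omega_0+O(a^2)$.

A shift of $\tilde\tau$ is an affine change of $x$, and thus a symmetry. The critical eigenvector has $l_0\neq0$, since otherwise all $l_j$ and $g_j$ would vanish. After applying symmetries and reparametrizing, we may therefore assume
\[
P(\vartheta)=a\cos\vartheta+a^2P_2(\vartheta)+a^3P_3(\vartheta)+\dots,
\]
where the $P_j$ contain no harmonics of order $0$ or $\pm1$. We introduce $K$ and $c$ by
\[
\kappa=\frac{4\pi^4K}{n^4},\quad K=K_2a^2+O(a^3),\qquad\Omega=2\pi+\frac{2\pi^2c}{n},\quad c=c_0+c_2a^2+O(a^3).
\]
By Lemma \ref{lem:spec}, $c_0\to0$ as $n\to\infty$. With $\zeta=x/n$, the function $\phi=\log u-x$ satisfies
\begin{equation}\label{eq:phi}
\phi(\zeta)=P(\Omega\zeta)+\frac{4\pi^4K}{n^2}\Big(2\zeta+\frac{\zeta^2}2+\frac{\Omega\zeta^2}{2n}P'(\Omega\zeta)\Big)+O(a^4).
\end{equation}

\emph{Step 2: the equation for $\phi$.} Let $Z_j$ be the average of $j$ independent exponential random variables of mean one, and put
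\[
\bT\phi(\zeta)=\log\E\,e^{\phi(\zeta-Z_n)},\qquad\bS\phi(\zeta)=\tfrac12\log\E\,e^{2\phi(\zeta-Z_{2n})}.
\]
The Taylor coefficients in $a$ of $e^{-x}\Lambda_j$ and $e^{-2x}\Gamma_j$ grow at most polynomially in $x$. Hence \eqref{eq:full} can be integrated from $-\infty$, coefficient by coefficient. This gives $\Lambda_n=e^{x+\bT\phi}$, $\Lambda_s=e^{x+\bT\bT\phi}$ and $\Gamma_s=e^{2x+2\bS\phi}$ as power series in $a$. The relation $u=U$ becomes
\begin{equation}\label{eq:E}
\mathcal E(\phi):=\phi-2\bT\phi+\bT\bT\phi-\log\Big(1+\varepsilon\big(e^{2\bS\phi-2\bT\phi}-1\big)\Big)=0 .
\end{equation}

We compute the limit of $n^2\mathcal E/(4\pi^4)$ as $n\to\infty$, using $\vartheta=\Omega\zeta$ as the independent variable. On periodic functions $\bT P=P+\frac{2\pi^2}{n}\bH_nP$, where
\[
\bH_nP(\vartheta)=\frac n{2\pi^2}\Big(\log\E\exp P\Big(\vartheta-\frac{2\pi^2c}n-\Omega(Z_n-1)\Big)-P(\vartheta)\Big).
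\]
The variable $Z_n-1$ has mean $0$, variance $1/n$ and third absolute moment $O(n^{-3/2})$. Taylor's formula therefore gives
\[
\bH_nP\to\bH P:=P''+P'^2-cP',\qquad\frac n{2\pi^2}\,(2\bS P-2\bT P)\to-P''.
\]
These limits hold for each multilinear term of the expansion in $P$, evaluated on trigonometric polynomials, and also after differentiation in $c$. Since
\[
P-2\bT P+\bT\bT P=\frac{2\pi^2}n\Big(\bH_n\Big(P+\frac{2\pi^2}n\bH_nP\Big)-\bH_nP\Big),
\]
the periodic part of \eqref{eq:phi} contributes $(\partial^2+(2P'-c)\partial)\bH P+\lambda P''$ in the limit.

Up to order $a^3$, the term of \eqref{eq:phi} containing $K$ enters only through the linear part of $\mathcal E$ and, paired with $a\cos\vartheta$, through its quadratic part. On products of polynomials and trigonometric polynomials, the linear part tends to the second difference $\phi(\zeta)-2\phi(\zeta-1)+\phi(\zeta-2)$, and the quadratic part tends to zero. So this term contributes $K(1+o(1))+aK\,o(1)$.

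In summary, the equations obtained from \eqref{eq:E} at orders $a^2$ and $a^3$ have coefficients which converge to those obtained from
\begin{equation}\label{eq:amp}
K+\big(\partial^2+(2P'-c)\partial\big)\big(P''+P'^2-cP'\big)+\lambda P''=0
\end{equation}
with $\lambda_0=1$ and $c_0=0$.

\emph{Step 3: the coefficients.} Up to order $a^3$, equation \eqref{eq:amp} reads
\[
K+P''''+\lambda P''-2cP'''+2P''^2+4P'P'''+4P'^2P''=0 .
\]
At order $a^2$ we find
\[
K_2+P_2''''+P_2''-1+3\cos2\vartheta=0,
\]
so $K_2=1$ and $P_2=-\frac14\cos2\vartheta$. At order $a^3$, the three nonlinear terms contribute $-2\cos\vartheta$, $5\cos\vartheta$ and $-\cos\vartheta$ to the first harmonic. Hence
\[
(2-\lambda_2)\cos\vartheta-2c_2\sin\vartheta=0,
\]
that is, $\lambda_2=2$ and $c_2=0$.

For finite $n$, the function $P_2$ also contains only second harmonics, because $D(ik\Omega_0/n)\ne0$ for $|k|\ge2$. So $(K_2,P_2)$ and then $(\lambda_2,c_2)$ solve linear systems of fixed size which converge to the two invertible systems just solved. Thus $K_2\to1$ and $\lambda_2\to2$.

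We fix $n$ so large that $K_2>0$ and $\lambda_2>0$, and then take $a$ small. The orbit is stable and $\kappa>0$. Setting $\xi=1/\kappa-x$ in \eqref{eq:form} gives \eqref{eq:ustar}. All $\Lambda_j$ and $\Gamma_j$ tend to zero as $\xi\to\infty$, so they are indeed the integrals associated with $u_*$.
\end{proof}

\section{Approximate steady states}\label{sec:approx}
We now fix the parameters. Let $n$ be as in Proposition \ref{prop:cycle} and put $F(h)=(1+\rho h)^{-1/\rho}$. Choose $0<\rho\le1/(3s)$ so small that, for every $\varepsilon\in(0,1)$,
\begin{equation}\label{eq:rho}
16\,Q_\infty^+\big(F^{2-s\rho},F^{1-s\rho}\big)(0)+2\,I^s\big(F^{2-s\rho}\big)(0)\le\tfrac14 .
\end{equation}
This is possible by dominated convergence: as $\rho\to0$, the left-hand side tends to
\[
16\big((1-\varepsilon)2^{-n}+\varepsilon(2/3)^{2n}\big)+2\cdot4^{-n}\le18\cdot2^{-n}<\tfrac14 .
\]
Let $\varepsilon,\mathcal O,\kappa,u_*$ be given by Proposition \ref{prop:cycle} for this $\rho$.

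For $\delta\in(0,\frac12]$ and $\eta>0$, let $\cA_\delta(\eta)$ be the set of functions $w:[0,\infty)\to(0,\infty)$ which are continuous on $[0,2]$ and satisfy
\[
w=u_*(\cdot-\delta)\ \text{ on }(2,\infty),\qquad|R|\le\eta\ \text{ on }[0,2].
\]
From now on $\Lambda,\beta,U,R,Y$ refer to $w$. Note that $R=0$ and $Y\in\mathcal O$ on $(2,\infty)$. We also put
\[
\|g\|=\sup_{\xi>2}\xi^m|g(\xi)| .
\]
Given a point $\xi\ge0$, we normalize at $\xi$ by setting
\[
X=\xi\beta(\xi),\qquad\hat w(y)=\frac{w(y/\beta(\xi))}{\beta(\xi)^s\Lambda(\xi)},\qquad\hat\Lambda(y)=\frac{\Lambda(y/\beta(\xi))}{\Lambda(\xi)}=I^s\hat w(y).
\]
The functions $\hat U$ and $\hat g$ are defined in the same way as $\hat w$.

\begin{lemma}\label{lem:trap}
There are $\eta_*\in(0,\frac1{10}]$ and constants $C_0,M,C$, independent of $\delta$, such that the following holds for all $w\in\cA_\delta(\eta_*)$ and $\xi\ge0$.
\begin{itemize}
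\item[(i)] $X\le C_0$ and $\frac12\le\hat w(X)\le2$.
\item[(ii)] $\hat\Lambda(X+h)\le F(h)$ and $\hat w(X+h)\le2F(h)^{1-s\rho}$ for $h\ge0$.
\item[(iii)] $\hat w+\hat w\hat\Lambda\le C\Psi_X$, and $\hat U$ is $C$-Lipschitz on $(X,\infty)$.
\item[(iv)] If $\xi\le2$ and $g$ vanishes on $[0,2]$, then $|\hat g|\le C\|g\|\Psi_X$.
\end{itemize}
\end{lemma}
\begin{proof}
By orbital stability there are a compact neighbourhood $\mathcal N$ of $\mathcal O$ and $S>0$ such that every solution of \eqref{eq:red} with $R=0$ and $Y(0)\in\mathcal N$ satisfies
\[
|Y-\mathbf 1|_\infty<\rho\ \text{ on }[0,S],\qquad Y(S)\in\operatorname{int}\mathcal N,\qquad\int_0^Sq\dd\tau>\frac{\kappa S}2 .
\]
By Gronwall's inequality these properties persist for measurable $R$ with $|R|\le\eta_*$, if $\eta_*$ is small. Iterating, we find that $|Y-\mathbf 1|_\infty\le\rho$ on $[0,\infty)$ and that
\begin{equation}\label{eq:growth}
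\beta(\xi')\ge C^{-1}\beta(\xi)\,e^{\kappa(\tau(\xi')-\tau(\xi))/2}\qquad\text{for }0\le\xi'\le\xi .
\end{equation}
Consequently
\[
\xi=\int_{\tau(\xi)}^{\tau(0)}\frac{\mathrm d\tau}{\beta}\le\frac{C_0}{\beta(\xi)} .
\]
As $\hat w(X)=y_0$, (i) follows.

By \eqref{eq:beta}, $|\partial_\xi(1/\beta)|=|q|\le\rho$. Integrating $\partial_\xi\log\Lambda=-\beta$ gives the first bound in (ii). The second follows from $w\le2\beta^s\Lambda$ and $|\mathrm d\log\beta/\mathrm d\log\Lambda|\le\rho$.

For $y<X$, (i) gives $\hat\Lambda(y)\le(X/y)^{C_0}$, and hence $\hat w(y)\le2(X/y)^{2C_0}$. Since $1/\rho-s\ge m$, the first part of (iii) holds with $M=\max\{m,3C_0\}$. Further, $|\partial_\xi U|\le C\beta U$ by \eqref{eq:red}. Together with \eqref{eq:growth} and (ii) this gives the Lipschitz bound.

Finally, on $[0,2]$ we have $\Lambda\ge C^{-1}$ and $C^{-1}\le\beta\le C\Lambda^\rho\le C\Lambda$. In (iv), $\hat g$ is supported in $\{y\ge2\beta(\xi)\}$, and there $|\hat g(y)|\le\|g\|\,y^{-m}\beta(\xi)/\Lambda(\xi)$. This proves (iv).
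\end{proof}

The exact steady state $u_*(\cdot-\delta)$ is singular at $\xi=\delta$. The next lemma says that a small residual can remove this singularity, but an arbitrarily small one cannot.

\begin{lemma}\label{lem:empty}
\begin{itemize}
\item[(i)] For every $\eta>0$, the set $\cA_\delta(\eta)$ contains a smooth function if $\delta$ is small enough.
\item[(ii)] For every $\delta\in(0,\frac12]$, the set $\cA_\delta(\eta)$ is empty if $\eta$ is small enough.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\chi:[0,\infty)\to[0,1]$ be smooth with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put
\[
w=\chi\,u_*(\cdot+\delta)+(1-\chi)\,u_*(\cdot-\delta).
\]
By \eqref{eq:ustar}, $w/u_*(\cdot+\delta)=1+O(\delta)$ uniformly on $[0,\infty)$. The operators defining $U$ are positive, and $u_*(\cdot+\delta)$ has residual zero. So $w$ has residual $O(\delta)$, which proves (i).

For the function $u_*(\cdot-\delta)$ we have $\xi\beta(\xi)\to\infty$ as $\xi\downarrow\delta$. Pick $\xi_0\in(\delta,2)$ where this quantity exceeds $C_0$. Every $w\in\cA_\delta(\eta)$ gives a solution of \eqref{eq:full} with the same data at $\xi=2$ and with $|R|\le\eta$. By continuous dependence, $\xi_0\beta(\xi_0)>C_0$ also holds for $w$ if $\eta$ is small. This contradicts Lemma \ref{lem:trap}(i).
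\end{proof}

We return to finite dimension. Below, $o(1)$ denotes a quantity which tends to zero as $d\to\infty$, uniformly in all functions and points considered. Constants are independent of $d$ and $\delta$.

\begin{lemma}\label{lem:cons}
Let $0<\eta\le\eta_*$ and $u=w+g$, where $w\in\cA_\delta(\eta)$, $g=0$ on $[0,2]$ and $\|g\|\le1$. Then on $[0,2]$
\begin{equation}\label{eq:inner}
\Big|\frac{Lu}\Lambda-1\Big|\le C\|g\|+o(1),\qquad\Big|\frac{Q(u,u)}{w\Lambda}+\frac R{1+R}\Big|\le C_1\big(\eta^2+\|g\|\big)+o(1).
\end{equation}
Moreover,
\begin{equation}\label{eq:outer}
\|Q(u,u)\|\le C\|g\|+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Let $\xi\le2$ and normalize at $\xi$. This leaves the quotients in \eqref{eq:inner} unchanged. By Lemmas \ref{lem:trap} and \ref{lem:limit}(i), all terms containing $g$ are $O(\|g\|)$. The first estimate then follows from Lemma \ref{lem:limit}(ii).

For the second, let $r=(\hat w-\hat U)\mathbf 1_{(X,\infty)}$ and $\psi=\hat w-r$. Then $|r|\le C\eta\Psi_X$, and $\psi$ is Lipschitz on $(X,\infty)$. By symmetry,
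\[
Q^+(\hat w,\hat w)=Q^+(\hat w+r,\psi)+Q^+(r,r),
\]
and likewise for $Q_\infty^+$. We apply Lemma \ref{lem:limit}(iii) to the first term and Lemma \ref{lem:limit}(i) to the second. This gives
\[
Q^+(\hat w,\hat w)(X)=\hat U(X)+O(\eta^2)+o(1).
\]
Since $U/w-1=-R/(1+R)$, we obtain \eqref{eq:inner}.

Now let $\xi>2$. By Lemma \ref{lem:trap} and \eqref{eq:ustar}, the function $y\mapsto\xi^mw(\xi y)$ is bounded by $C\Psi_1$ and is $C$-Lipschitz on $(1,\infty)$. Also $\xi^m|g(\xi y)|\le C\|g\|\Psi_1(y)$. As $R(\xi)=0$, Lemma \ref{lem:limit} with $X=1$ yields
\[
|Q(u,u)(\xi)|\le\xi^{s-2m}\big(C\|g\|+o(1)\big).
\]
This implies \eqref{eq:outer}, because $m>s$.
\end{proof}

\section{Finite-time blow-up}\label{sec:blowup}
Let $f(t,v)=u(t,|v|^2)$ be a solution from Lemma \ref{lem:local} which is positive for $|v|^2\le2$. Given $\delta$, we decompose it as
\[
u=w+g,\qquad w=u\ \text{ on }[0,2],\qquad w=u_*(\cdot-\delta)\ \text{ on }(2,\infty).
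\]
On $[0,2]$ we measure the logarithmic time derivative in units of the local collision frequency,
\[
\omega=\frac{\partial_t\log u}{\Lambda}.
\]
The following maximum principle is the key estimate for the evolution. It does not depend on the size of $u$.

\begin{lemma}\label{lem:max}
Suppose that at some time $w\in\cA_\delta(\eta_*)$ and $\|g\|\le1$. If $|\omega|$ attains its maximum $\bar\omega\in(0,1]$ over $[0,2]$ at $\xi$, then at this point
\[
\frac{\partial_t|\omega|}\Lambda\le-\Big(\frac34-2\bar\omega\Big)\bar\omega+C\|g\|+o(1).
\]
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:B} gives $u_{tt}=2Q^+(u_t,u)-uLu_t-u_tLu$. Hence on $[0,2]$
\begin{equation}\label{eq:omega}
\frac{\partial_t\omega}\Lambda=\frac{2Q^+(u_t,u)-uLu_t}{u\Lambda^2}-\omega\Big(\frac{Lu}\Lambda+\omega+\frac{\partial_t\Lambda}{\Lambda^2}\Big).
\end{equation}
We have $|w_t|\le\bar\omega w\Lambda$ on $[0,\infty)$. Since $\Lambda=I^sw$ decreases in $\xi$, it follows that $|\partial_t\Lambda|\le\bar\omega\Lambda^2$. By \eqref{eq:inner}, the bracket in \eqref{eq:omega} is therefore at least $1-2\bar\omega-C\|g\|-o(1)$.

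To estimate the first term on the right of \eqref{eq:omega}, we normalize at $\xi$. By \eqref{eq:outer} we have $\|g_t\|\le C\|g\|+o(1)$. Recall that $\Lambda\ge C^{-1}$ on $[0,2]$. So by Lemmas \ref{lem:trap}(iv) and \ref{lem:limit}(i), the terms containing $g$ or $g_t$ contribute at most $C\|g\|+o(1)$. As $\hat w(X)\ge\frac12$, the remaining terms are bounded in modulus by
\[
\bar\omega\Big(4\,Q^+(\hat w\hat\Lambda,\hat w)(X)+L(\hat w\hat\Lambda)(X)\Big).
\]
On $(X,\infty)$ we replace $\hat w$ and $\hat\Lambda$ by their Lipschitz majorants from Lemma \ref{lem:trap}(ii). By Lemma \ref{lem:limit} and \eqref{eq:rho}, the last expression is then at most $\bar\omega/4+o(1)$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For every sufficiently large integer $n$ there exist $\varepsilon\in(0,1)$ and $d_0$ with the following property. Let $d\ge d_0$ and $\gamma=-d+4n$, and let $b$ be the smooth positive kernel \eqref{eq:b}. Then there is a relatively open set of non-negative radial Schwartz functions, containing functions with compact support, such that for every $f_0$ in this set the solution of \eqref{eq:B} has a finite life span $T$. Moreover,
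\[
\lim_{t\uparrow T}f(t,0)=\infty,\qquad\text{and}\qquad\sup_{t<T,\ |v|\ge r}f(t,v)<\infty\quad\text{for every }r>0 .
\]
\end{theorem}

\begin{remark}
(i) The exponent lies in the range $-d<\gamma<0$, and $b$ is bounded above and below. Gain and loss term are thus separately well defined, and the equation is locally well posed by Lemma \ref{lem:local}. Since $|\gamma|=d-4n$ is much larger than $\sqrt d$, there is no conflict with \cite{ISV}.

(ii) The particular formula \eqref{eq:b} is inessential. The proof applies to any sequence of even, bounded, non-negative angular kernels with the same normalization for which $\nu_d\to\nu$ weakly.

(iii) We have not made $n$ and $d_0$ explicit. The smallest dimension in which blow-up occurs remains unknown, and the argument does not treat kernels without angular cutoff.
\end{remark}

\begin{proof}
We keep the parameters fixed in Section \ref{sec:approx}. Choose $\eta_0\in(0,\eta_*]$ with $C_1\eta_0\le\frac1{10}$. By Lemma \ref{lem:empty} there are $\delta$, a smooth function $w_0\in\cA_\delta(\eta_0/20)$, and $\eta_1\in(0,\eta_0)$ such that $\cA_\delta(\eta_1)=\emptyset$. Put
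\[
c_*=\tfrac14\,I^su_*(2-\delta),\qquad\eta(t)=\eta_0e^{-c_*t},
\]
and define $t_1$ by $\eta(t_1)=\eta_1$. For all functions in the classes $\cA_\delta$ we have $\Lambda\ge4c_*$ on $[0,2]$. None of these quantities depends on $d$.

Consider any sequence of dimensions $d\to\infty$ and of non-negative radial Schwartz data with
\begin{equation}\label{eq:data}
\sup_{\xi\ge0}\,(1+\xi)^m|u(0,\xi)-w_0(\xi)|\to0 .
\end{equation}
We claim that eventually along this sequence
\begin{equation}\label{eq:boot}
\max_{[0,2]}|R|<\eta(t),\qquad\max_{[0,2]}|\omega|<\frac{\eta(t)}3,\qquad\|g\|<1
\end{equation}
for all $t\in[0,T)\cap[0,t_1]$.

At $t=0$ we have $\|g\|\to0$, and eventually $|R|\le\eta_0/10$. By \eqref{eq:inner}, $|\omega|\le\eta_0/9+\eta_0/10+o(1)$. So \eqref{eq:boot} holds initially.

Suppose that $t'\in(0,T)\cap(0,t_1]$ is the first time at which one of the three inequalities becomes an equality. On $[0,t']$ we have $\|g_t\|\le C\|g\|+o(1)$ by \eqref{eq:outer}. Gronwall's inequality gives $\|g(t')\|\to0$, so the third inequality remains strict.

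Next, write $\eta=\eta(t')\in[\eta_1,\eta_0]$. By \eqref{eq:inner},
\[
|R|\le(1+\eta)\Big(\frac\eta3+C_1\eta^2+o(1)\Big)\le\frac\eta2+o(1).
\]
Hence the first inequality remains strict as well.

Therefore $|\omega|=\bar\omega:=\eta/3$ at some point $(t',\xi)$ with $\xi\in[0,2]$. Since $t'$ is the first such time, $\partial_t|\omega|\ge-c_*\bar\omega$ there. On the other hand $\eta_1/3\le\bar\omega\le\frac1{30}$, so Lemma \ref{lem:max} eventually gives
\[
\partial_t|\omega|\le-\tfrac12\Lambda\bar\omega\le-2c_*\bar\omega .
\]
This contradiction proves the claim.

The sequence was arbitrary. Hence there are $d_0$ and $\iota>0$ such that \eqref{eq:boot} holds on $[0,T)\cap[0,t_1]$ whenever $d\ge d_0$ and the supremum in \eqref{eq:data} is less than $\iota$. This condition defines a relatively open set of data. Since $w_0(\xi)=O(\xi^{-s-1/\kappa})$ and $1/\kappa>1$, the set contains smooth truncations of $w_0$ with compact support.

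If $T>t_1$ for such a datum, then \eqref{eq:boot} gives $w(t_1)\in\cA_\delta(\eta_1)$, which is impossible. Thus $T\le t_1$, and $\|f(t)\|_{L^\infty}\to\infty$ as $t\uparrow T$ by Lemma \ref{lem:local}.

Finally, \eqref{eq:boot} is valid on all of $[0,T)$. Lemma \ref{lem:trap}(i),(ii) at $\xi=0$ gives $\|f(t)\|_{L^\infty}\le4f(t,0)+1$, so $f(t,0)\to\infty$. Lemma \ref{lem:trap}(iii) at $\xi=2$ gives $f(t,v)\le C(1+|v|^{-2M})$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}
{\footnotesize
\bibitem{ACI}
Andr\'easson, H.; Calogero, S.; Illner, R.: On blowup for gain-term-only classical and relativistic Boltzmann equations. Math.\ Methods Appl.\ Sci.\ {\bf 27} (2004), 2231--2240.
\bibitem{Ark}
Arkeryd, L.: $L^\infty$ estimates for the space-homogeneous Boltzmann equation. J.\ Stat.\ Phys.\ {\bf 31} (1983), 347--361.
\bibitem{Car}
Carleman, T.: Sur la th\'eorie de l'\'equation int\'egrodiff\'erentielle de Boltzmann. Acta Math.\ {\bf 60} (1933), 91--146.
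\bibitem{Chen}
Chen, J.: Nearly self-similar blowup of the slightly perturbed homogeneous Landau equation with very soft potentials. arXiv:2311.11511.
\bibitem{Dav}
Davey, B.: Parabolic theory as a high-dimensional limit of elliptic theory. Arch.\ Ration.\ Mech.\ Anal.\ {\bf 228} (2018), 159--196.
\bibitem{EV}
Escobedo, M.; Vel\'azquez, J.\ J.\ L.: Finite time blow-up and condensation for the bosonic Nordheim equation. Invent.\ Math.\ {\bf 200} (2015), 761--847.
\bibitem{GS}
Guillen, N.; Silvestre, L.: The Landau equation does not blow up. Acta Math.\ {\bf 234} (2025), 315--375.
\bibitem{HKW}
Hassard, B.\ D.; Kazarinoff, N.\ D.; Wan, Y.-H.: {\em Theory and applications of Hopf bifurcation}. London Math.\ Soc.\ Lecture Note Ser.\ {\bf 41}, Cambridge University Press, 1981.
\bibitem{ISV}
Imbert, C.; Silvestre, L.; Villani, C.: On the monotonicity of the Fisher information for the Boltzmann equation. arXiv:2409.01183.
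\bibitem{LY}
Li, P.; Yau, S.-T.: On the parabolic kernel of the Schr\"odinger operator. Acta Math.\ {\bf 156} (1986), 153--201.
\bibitem{MM}
Marsden, J.\ E.; McCracken, M.: {\em The Hopf bifurcation and its applications}. Springer, 1976.
\bibitem{Sil}
Silvestre, L.: Regularity estimates and open problems in kinetic equations. arXiv:2204.06401.
\bibitem{V98}
Villani, C.: On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations. Arch.\ Ration.\ Mech.\ Anal.\ {\bf 143} (1998), 273--307.
\bibitem{V02}
Villani, C.: A review of mathematical topics in collisional kinetic theory. Handbook of mathematical fluid dynamics, Vol.\ I, 71--305, North-Holland, 2002.
\bibitem{V25}
Villani, C.: Fisher information in kinetic theory. arXiv:2501.00925.
}
\end{thebibliography}
\end{document}
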